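\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{times}
\numberwithin{equation}{section}

\def\cb{\mathbb{C}} \def\pb{\mathbb{P}} \def\rb{\mathbb{R}}
\def\zbb{\mathbb{Z}} \def\qb{\mathbb{Q}}
\def\oc{\mathcal{O}} \def\ac{\mathcal{A}} \def\bc{\mathcal{B}}
\def\ec{\mathcal{E}} \def\fc{\mathcal{F}} \def\gc{\mathcal{G}}
\def\jc{\mathcal{J}} \def\qc{\mathcal{Q}} \def\xc{\mathcal{X}}
\def\af{\mathfrak{a}} \def\cf{\mathfrak{c}}
\def\ot{\otimes} \def\om{\omega} \def\phi{\varphi} \def\eps{\varepsilon}
\DeclareMathOperator{\Td}{Td} \DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\lgth}{length} \DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Upper bounds for the analytic torsion of projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
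\maketitle

\textbf{Abstract.}
\textit{Using the Frobenius morphism, we show that the analytic torsion of a
sufficiently positive line bundle on any projective manifold is bounded from
above independently of its metric, and that the torsion of the adjoint bundle
is a proper function on the smooth part of every ample linear system.}

\section{Introduction}
The analytic torsion $\tau$ of Ray and Singer~\cite{RS} is known explicitly in
few cases. Among them are the Hermitian symmetric spaces~\cite{Ko} and the
Hirzebruch surfaces, which Mourougane~\cite{Mou} treated with the arithmetic
Riemann-Roch theorem. To use that theorem in the other direction, and produce
small sections, one needs an upper bound for $\tau$. Bismut and
Vasserot~\cite{BV} provide it for the high powers of one fixed positive metric.
Gillet and Soul\'e~\cite{GS1,GS2} conjectured that the regularized determinants
which make up the torsion are bounded from above when the metric on the bundle
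varies. Bounds of this kind were obtained on curves~\cite{GS2,Fa,Be}, for
positively curved metrics on some Fano manifolds~\cite{Be}, and for invariant
metrics on toric manifolds~\cite{Ha}.

One can also let the manifold vary. The determinant of the Laplacian is a proper
function on the moduli space of hyperbolic curves~\cite{Wo}, and this leads to
the compactness of isospectral sets~\cite{OPS}. In higher dimension, Eriksson and
Freixas i Montplet~\cite{EF}, building on work of Yoshikawa~\cite{Yo}, computed the
rate at which the torsion diverges when an isolated singularity appears. They
conjectured its sign. They also asked whether, more generally,
$\exp\tau(X,K_X)$ extends continuously to the space of all hypersurfaces of given
degree in projective space.

We treat both kinds of variation, in every dimension and with no assumption of
symmetry. Our sign convention is that of~\cite{Mou}, so that $\tau=\log\det'\Delta$
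on a curve.

\medskip
\textbf{Main theorem.}
\textit{Let $Y$ be a connected projective manifold of dimension $d$ with a
K\"ahler form $\om$. There is a constant $c>0$, depending only on $(Y,\om)$, such
that the following holds for every Hermitian line bundle $(L,h_0)$ with
$c_1(L,h_0)\geq c\,\om$.}

\textit{{\rm (A)} There are $C,\eps>0$ such that every smooth metric
$h=h_0e^{-\phi}$ with $c_1(L,h)\geq c\,\om$ satisfies}
$$\tau(Y,\om,L,h)\leq C-\eps\int_Y(\sup\phi-\phi)\,c_1(L,h)^d.$$

\textit{{\rm (B)} Assume $d\geq2$. Let $D$ be any ample line bundle and
$\Sigma\subset|D|$ the set of singular divisors. There are $C,\eps>0$ such that
every smooth $X\in|D|$, with the metrics induced by $\om$ and $h_0$, satisfies}
$$\tau(X,K_X\ot L)\leq C+\eps\log\dist(X,\Sigma).$$

\medskip
Part (A) is the bound of Gillet and Soul\'e for the total torsion, under a
positivity assumption. It turns the arithmetic Riemann-Roch theorem into an
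inequality which is uniform in the metric (see \ref{conclA}). It does not bound
each determinant separately, and our constant $C$ is not effective.

In part (B) the limit divisor is arbitrary: it may have non-isolated singularities
or multiple components. It follows that the torsion attains its maximum on
$|D|\setminus\Sigma$ and that isospectral families of hypersurfaces cannot
degenerate. The case of an isolated singularity gives the weak form of the
conjecture of~\cite{EF}.

Some positivity is needed in both parts, as Hirzebruch surfaces show. The bound (A)
fails for the positively curved metrics on the polarization of $S_k$ used
in~\cite{Mou}, as soon as $k\geq5$. The bound (B) fails for quadric surfaces and
trivial $L$. So the continuity question of~\cite{EF} has a negative answer as it
stands, and a positive one after a twist which does not depend on the degree.

Our method is to reduce both statements to degenerations over a curve, in the spirit
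of~\cite{Pa,BHJ}. The torsion then diverges at a rate governed by the difference
between an intersection number, which involves the Todd class, and the colength
of a multiplier or adjoint ideal. We compare these two numbers modulo a large prime.
That the Cartier operator preserves such ideals is the familiar half of their
comparison with test ideals~\cite{HY,Ta}. The Frobenius pull-back makes the Todd
class disappear from the Riemann-Roch formula, and we restore it by means of a vector
bundle whose Chern character is a multiple of $\Td(Y)$.

\section{Preliminaries}
We fix a very ample line bundle $H$ on $Y$, with Fubini-Study form $\om_H$. Let
$At(H)$ be the bundle of differential operators of order $\leq1$ on $H$. It
is unchanged when $H$ is replaced by a power, so we may assume that $At(H)\ot H$ is
globally generated. We write $dd^c=\frac{i}{2\pi}\partial\overline\partial$, and
$[\ \cdot\ ]_n$ for the component of bidegree $(n,n)$. In intersection numbers a
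line bundle stands for its first Chern class. Pull-backs are often omitted.

\subsection{On the analytic torsion}
If $\zeta_q$ is the spectral zeta function of the Dolbeault Laplacian on $L$-valued
$(0,q)$-forms, then $\tau=\sum_q(-1)^qq\,\zeta_q'(0)$. The Quillen metric on
$\lambda(L)=\bigotimes_q\det H^q(Y,L)^{(-1)^q}$ is
$\|\cdot\|_Q^2=e^{-\tau}\|\cdot\|^2_{L^2}$. Along the path $h_0e^{-s\phi}$, the anomaly
formula of~\cite{BGS} reads
\begin{equation}\label{anomaly}
\frac{d}{ds}\log\|\cdot\|^2_Q=-\int_Y\phi\,\Td(Y,\om)\exp\big(c_1(L,h_0)+s\,dd^c\phi\big).
\end{equation}

\subsection{With arcs}
Let $S$ be a projective manifold and $U\subset S$ a dense Zariski open set. An
\emph{arc} is a morphism $\gamma:T\to S$ with $\gamma(T\setminus0)\subset U$, where $T$ is
a smooth affine curve carrying a function $t$ whose only zero $0$ is simple. We
shrink $T$ freely, and we use $t$ as a coordinate near $0$.

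Let $P$ be a projective manifold and $W\subset P\times S$ an irreducible subvariety,
smooth over $U$ with fibers $W_s$ of dimension $n$. Let $\xi$ be a section over $W$ of a
Hermitian line bundle on $P\times S$, without zeros over $U$. For an arc $\gamma$, let
$W_\gamma\subset P\times T$ be the closure of the family induced over $T\setminus0$, and
$E$ the divisor of $\xi$ on $W_\gamma$.

\begin{lemma}\label{lem:fiber}
Let $\Phi$ be a closed real $(n,n)$-form on $P\times S$ with rational class, and
$\psi(s)=\int_{W_s}\log|\xi|^2\,\Phi$. There is a positive semi-algebraic function $\rho$
on $U$ with $\psi=\log\rho+O(1)$. Along an arc,
$\psi=\big(\int_E\Phi\big)\log|t|^2+O(1)$.
\end{lemma}
\begin{proof}
After blowing up $S$ outside $U$ and taking the strict transform of $W$, we may assume
that $\pi:W\to S$ is flat. If $\beta$ is the Chern form of the line bundle, the
Poincar\'e-Lelong formula gives
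$$dd^c\psi=\pi_*([\operatorname{div}\xi]\wedge\Phi)-\pi_*(\beta\wedge\Phi).$$
The first current is closed, of order zero, and supported on $S\setminus U$. It is
therefore a divisor $\sum a_iD_i$. The second lies between
$\pm C\pi_*\Omega^{n+1}$, where $\Omega$ is a Fubini-Study form on $P\times S$. The
current $\pi_*\Omega^{n+1}$ has continuous local potentials, because the metric of the
Deligne pairing of a flat projective family is continuous~\cite{Mor}. If a sum of two
plurisubharmonic functions is locally bounded, so is each of them. Hence
$\pi_*(\beta\wedge\Phi)$ has bounded local potentials, and
$\psi=\sum a_i\log|s_{D_i}|^2+O(1)$.

The same argument over a curve gives the last assertion. Applied to arcs transverse to
the $D_i$, it shows that the $a_i$ are rational.
\end{proof}

The next lemma is proved in the appendix.

\begin{lemma}\label{lem:arcs}
Let $(Z_s)_{s\in U}$ be a semi-algebraic family of compact submanifolds of a projective
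space, all of the same dimension, and $I(s)=\int_{Z_s}F\,d\mathrm{vol}$, where $F\geq0$
is semi-algebraic on the total space. Let $\rho>0$ and $0<\delta\leq\frac12$ be
semi-algebraic functions on $U$, such that $\rho$ and $F$ are bounded on each set
$\{\delta\geq y\}$, $y>0$. Assume that along every arc for which $\delta\to0$ as
$t\to0^+$, we have $\rho I=O(t^\eta)$ for some $\eta>0$. Then $\rho I\leq C\delta^\eps$ on
$U$ for some $C,\eps>0$.
\end{lemma}

We will also use the following estimate. Let $Z\to T$ be proper, with $Z$ smooth of
dimension $n+1$ and $t=\prod z_i^{b_i}$ in local coordinates. If $\Omega$ is an
$(n+1,0)$-form with $|\Omega|\leq C|dz|/\prod_{b_i>0}|z_i|$, integration in polar
coordinates gives
\begin{equation}\label{logest}
\int_{Z_t}|\Omega/dt|^2=O\big(|t|^{-2}\,|\log|t||^n\big).
\end{equation}

\subsection{Some characteristic classes}
\begin{lemma}\label{lem:G}
There is a vector bundle $G$ on $Y$, of some rank $r>0$, with $\ch(G)=r\Td(Y)$ in
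$CH(Y)_\qb$.
\end{lemma}
\begin{proof}
Let $\mathcal{C}$ be the set of classes $\ch(G)/\rk G$. Tensor products and direct sums
show that it is stable under products and under rational convex combinations.

Given a bundle $G$, choose exact sequences of bundles
$0\to G_1\to(H^{-l})^{\oplus k}\to G\to0$ and $0\to H^{-l}\to\oc^{\oplus s}\to G_2\to0$.
Then $-[G]=[G_1]+k[G_2]-ks[\oc]$. So every element of $K_0(Y)$ is the difference of a
bundle and a trivial bundle. Since $\ch:K_0(Y)_\qb\to CH(Y)_\qb$ is onto, every class $x$
without constant term has a positive multiple of the form $\ch(G)-\rk G$. Hence
$1+\eps x\in\mathcal{C}$ for all small rational $\eps>0$.

Take $x=\log\Td(Y)$. The class $\exp(x/k)$ is the average of the classes
$1+d\,x^i/(i!\,k^i)$, $1\leq i\leq d$. It lies in $\mathcal{C}$ for large $k$, and so does
its $k$-th power.
\end{proof}

We fix $G$. We also fix an integer $b$ and an exact sequence
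\begin{equation}\label{resol}
G_d\to\cdots\to G_0\to G\to0,
\end{equation}
where each $G_i$ is a sum of bundles $H^{-l}$ with $0\leq l\leq b$.

\subsection{With the Frobenius morphism}
Any finite collection of complex algebraic data descends to a finitely generated
subring $\Lambda$ of $\cb$. After inverting an element of $\Lambda$, we may assume that the
data are flat over $\Lambda$, and that smoothness, exact sequences and direct images are
preserved by specialization. If $\af$ is one of the given ideals, generic freeness
applied to $\bigoplus\af^j/\af^{j+1}$ makes all the $\oc/\af^j$ flat. For each large prime
$p$ we specialize along a homomorphism $\Lambda\to\overline{\mathbb{F}}_p$ and keep the same
notation. We write $F$ for the absolute Frobenius. The functor $F^*$ is exact on smooth
varieties. Constants in $O(\cdot)$ do not depend on $p$. We need three facts.

\smallskip
(F1) \emph{Let $Z\to Y\times T$ be projective, $\fc$ a coherent sheaf on $Z$, and
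$M_1,\dots,M_s$ semi-ample line bundles such that $H\ot M_1\ot\dots\ot M_s$ is ample.
There is $j_0$ such that, for large $p$, for $j_i\geq j_0$, $l\geq0$ and $a>b$, the sheaf
$$\fc\ot M_1^{j_1}\ot\dots\ot M_s^{j_s}\ot H^l\ot F^*(G\ot H^a)$$
has no higher cohomology.}

Indeed, the cohomology vanishes above degree $d$ once the higher direct images on
$Y\times T$ do. So \eqref{resol} allows us to replace the last factor by positive powers
of $H^p$. The assertion is then Serre's theorem on a product of projective spaces over
$\Lambda$, and it specializes by flatness. In the same way, if $\pi$ is the blow-up of
$\af$ and $E$ its exceptional divisor, then $R\pi_*\oc(-jE)=\af^j$ for $j\geq j_0$.

\smallskip
(F2) \emph{Let $E$ be a projective scheme of dimension $n$ mapping to $Y$, with line
bundles $M_i$. Uniformly for $j_i=O(p)$,}
$$\chi\Big(E,\bigotimes M_i^{j_i}\ot F^*G\Big)
=r\,p^n\int_E\Td(Y)\exp\Big(\sum\frac{j_i}{p}M_i\Big)+O(p^{n-1}).$$
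Indeed $F^*$ acts on $K_0(Y)$ as the Adams operation $\psi^p$, which multiplies $\ch_i$ by
$p^i$. By flatness we may compute with $\psi^p[G]$ in characteristic zero, where the
Riemann-Roch theorem \cite[18.3]{Fu} applies.

\smallskip
(F3) Let $y=(y_0,\dots,y_d)$ be \'etale coordinates on an open subset of $Y\times T$. A
rational function $g$ can be written uniquely as $g=\sum g_u^p\,y^u$, with $0\leq u_i<p$.
Let $v$ be the order along a prime divisor of a smooth birational model of this open set,
and $A(v)=1+v(dy)$ its log discrepancy. \emph{Then}
\begin{equation}\label{cartier}
v(g_u)+A(v)\geq\frac{v(g)+A(v)}{p}.
\end{equation}
Indeed $g_u\,dy$ is the image of $g\prod y_i^{p-1-u_i}dy$ under the Cartier operator. This
operator does not depend on the coordinates. In coordinates adapted to $v$, one sees that it
takes a form of order $k-1$ to a form of order at least $k/p-1$.

\smallskip
We say that a coherent sheaf $\fc$ on $Y\times T$ \emph{satisfies Kodaira vanishing} if
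$H^q(\fc\ot K_Y\ot M)=0$ for all $q>0$ and all ample line bundles $M$ on $Y$.

\begin{lemma}\label{lem:frob}
There is an integer $a_0\geq0$, depending only on $(Y,H,G)$, with the following property. Let
$\ac\subset\bc$ satisfy Kodaira vanishing and agree outside $t=0$. Let $a\geq a_0$. Then
$\ac\ot H^a$ is globally generated, and
$$\lgth\frac{H^0(F^*(\bc\ot G\ot H^a))}{H^0(F^*(\ac\ot G\ot H^a))}
=r\,p^{d+1}\lgth\frac{H^0(\bc\ot H^a)}{H^0(\ac\ot H^a)}+O(p^d),$$
where the length on the right is computed in characteristic zero.
\end{lemma}
\begin{proof}
The first step follows Arapura~\cite{Ar}. The sheaves $\ac$ and $\bc$ are $k$-regular with
respect to $H$, for some $k$ depending only on $(Y,H)$. This gives global generation. Choose
$k'\geq1$ such that $\oc_Y$ is $k'$-regular. If $\fc$ is $k$-regular, generators of
$H^0(\fc\ot H^k)$ give a surjection $(H^{-k})^{\oplus s}\to\fc$. By Mumford's lemma its kernel
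is $(k+k')$-regular. Iterating, we resolve $\ac$ and $\bc$, up to step $d$, by sums of bundles
$H^{-l}$ with $l\leq k+dk'$. We reduce these resolutions modulo $p$, apply $F^*$, and use
\eqref{resol}. For $a>k+dk'+b$, neither of the two sheaves on the left has higher cohomology.

With $\qc=(\bc/\ac)\ot H^a$, the two lengths are thus $\chi(F^*(\qc\ot G))$ and $\chi(\qc)$.
By additivity we may assume $t\qc=0$, so that $\qc$ is a sheaf on $Y$. Its Frobenius pull-back
on $Y\times T$ is then an extension of $p$ copies of its Frobenius pull-back on $Y$. Hence
$$\chi(F^*(\qc\ot G))=p^{d+1}\int_Y\ch(\qc)\ch(G)+O(p^d)=r\,p^{d+1}\chi(\qc)+O(p^d).\qedhere$$
\end{proof}

\subsection{On the choice of $c$}
We fix an integer $a\geq a_0+b+2$ so large that $H^a\ot K_Y^{-1}$ is ample and that
\begin{equation}\label{toddpos}
\frac12\,\frac{\alpha^d}{d!}\leq\big[\Td(Y,\om)e^\alpha\big]_d\leq2\,\frac{\alpha^d}{d!}
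\qquad\text{whenever }\alpha\geq a\,\om_H.
\end{equation}
This is possible because $\om_H^i\wedge\alpha^{d-i}\leq a^{-i}\alpha^d$. For the same reason,
\eqref{toddpos} holds on every $d$-dimensional variety mapping to $Y$. We then choose $c$ with
$$c\,\om\geq(a+1)\om_H\quad\text{and}\quad c\,\om+c_1(K_Y,\om)\geq(a+1)\om_H.$$

\section{Using multiplier ideals}
In this section we prove part (A). We set $L_1=L\ot H^{-a}$. Its curvature is
$\theta=c_1(L,h_0)-a\,\om_H\geq\om_H$.

\subsection{On the anomaly term}
Let $(\sigma_i)_{1\leq i\leq k_0}$ be a basis of $H^0(Y,L)$. Put
\begin{align*}
I(\phi)&=\int_{Y^{k_0}}|\det\sigma_i(x_j)|^2_{h_0}\prod_je^{-\phi(x_j)}\om^d(x_j),\\
\ec(\phi)&=\int_0^1\!\!\int_Y\phi\,\mu_{s\phi}\,ds,\qquad
\mu_\phi=\big[\Td(Y,\om)\exp(c_1(L,h_0)+dd^c\phi)\big]_d.
\end{align*}
Up to a constant factor, $I(\phi)$ is the Gram determinant of the $\sigma_i$. The bundle $L$ has
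no higher cohomology, so \eqref{anomaly} gives
\begin{equation}\label{tauA}
\tau(Y,\om,L,h_0e^{-\phi})=\log I(\phi)+\ec(\phi)+\text{constant}.
\end{equation}
The differential of $\ec$ is $\mu_\phi$. By \eqref{toddpos}, $\ec$ is increasing on the convex
set $\{\theta+dd^c\phi\geq0\}$. Let $\phi\leq0$ be in this set, and
$\alpha_s=c_1(L,h_0)+s\,dd^c\phi$. We have $\alpha_s\leq4\alpha_{s'}$ for $s\in[0,1]$ and
$s'\in[\frac14,\frac34]$. So $\mu_{s\phi}\leq4^{d+1}\mu_{s'\phi}$, and
\begin{equation}\label{compare}
\int_Y|\phi|\,\mu_{s\phi}\leq2\cdot4^{d+1}|\ec(\phi)|\qquad(0\leq s\leq1).
\end{equation}

\subsection{On the colength of multiplier ideals}
Let $m\geq1$. Consider finitely many sections of $L_1^m$ over $Y\times T$ which have no common
zero outside $t=0$, and which do not all vanish on $Y\times0$. Let $\af$ be the ideal they
generate, and $E$ the exceptional divisor of its blow-up. Choose a log resolution of $t\af$ which
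is an isomorphism outside $t=0$. The multiplier ideal $\jc=\jc(\af^{1/m})$ consists of the
functions $g$ such that
$$v(g)+A(v)>v(\af)/m$$
for every component $v$ of the special fiber of the resolution. Put
$$\ell=\lgth\frac{H^0(Y\times T,L)}{H^0(Y\times T,\jc\ot L)},\qquad
e=\int_0^{1/m}\!\!\int_E\Td(Y)\exp(L-xE)\,dx.$$

\begin{prop}\label{prop:A}
There are $\eps_0\in(0,1)$ and $C_0$, independent of $m$, $T$ and $\af$, such that
$\ell\leq(1-\eps_0)e+C_0$.
\end{prop}
\begin{proof}
We reduce modulo a large prime $p\equiv-1\pmod m$. Set $j=(p+1)/m$ and $\gc=F^*(G\ot L)$. By
\eqref{cartier}, all the components $g_u$ of an element $g$ of $\af^j$ lie in $\jc$. Hence
$$V':=H^0(\af^j\ot\gc)\ \subset\ V:=H^0(F^*\jc\ot\gc)\ \subset\ H^0(Y\times T,\gc).$$
By Nadel's theorem \cite[9.4]{La}, $\jc\ot L_1$ satisfies Kodaira vanishing. So $V$ has colength
$r\ell p^{d+1}+O(p^d)$, by Lemma~\ref{lem:frob}. On the blow-up of $\af$ we have
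$$\gc(-jE)=L_1^{-1}\ot\big(L_1^m(-E)\big)^j\ot F^*(G\ot H^a).$$
By (F1) and (F2), the colength of $V'$ is
$\sum_{0\leq i<j}\chi(E,\gc(-iE))=r\,e\,p^{d+1}+O(p^d)$. Therefore
\begin{equation}\label{gainA}
\lgth V/V'=r(e-\ell)p^{d+1}+O(p^d),
\end{equation}
and in particular $e\geq\ell\geq0$. It remains to bound this length from below.

Let $v$ be a component which maximizes $\vartheta=\big(v(\af)/m-A(v)\big)/v(t)$. Write $A=A(v)$
and $k=\lfloor\vartheta\rfloor+1\geq0$. Then $t^k\in\jc$, so that $\ell\leq kk_0$. Let
$\nu=L_1\cdot H^{d-1}$. If $k\leq2\nu$ we are done, with $C_0=2\nu k_0$. Assume $k\geq2\nu+1$.

One generator of $\af$ does not vanish on $Y\times0$. Its multiplicity at any point of this fiber
is at most $m\nu$. This gives $v(\af)\leq m\nu A$ \cite[9.5.13]{La}. Hence
$$\frac{A}{v(t)}\geq\frac{k-1}{\nu}\geq2,\qquad
\frac{v(\af)}{m}\geq(k-1)v(t)+A\geq k\,v(t)+\frac A2.$$
So every element of $V'$ has order at least $pk\,v(t)+pA/2$ along $v$.

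Choose a closed point $x$ in the center of $v$, and put $l=\lfloor p/(5H^d)\rfloor$. The bundle
$\gc\ot H^{-l}$ on $Y$ is globally generated. Let $s_0$ be a section which does not vanish at $x$.
The module
$$B=t^{pk}s_0\,H^0(Y\times T,H^l)$$
is contained in $V$, because $t^{pk}\in F^*\jc$. Let $s\in H^0(Y\times T,H^l)$ be not divisible by
$t$. Its multiplicity at $x$ is at most $lH^d<p/4$. We claim that $v(s)<pA/4$. Otherwise, by
\eqref{cartier}, all the components of $s^4$ would have positive order along $v$. They would vanish
at $x$, and $s^4$ would have multiplicity at least $p$.

Consequently $t^{pk+i}s_0s\in V'$ forces $i>pA/4v(t)$. As $B$ has rank at least $l^d/d!$,
$$\lgth V/V'\geq\frac{l^d}{d!}\cdot\frac{p(k-1)}{4\nu}.$$
Let $p$ tend to infinity in \eqref{gainA}. We get $e-\ell\geq c'k\geq c'\ell/k_0$, where $c'>0$
depends only on $d$, $H^d$, $r$ and $\nu$.
\end{proof}

We may and do take $\eps_0$ rational.

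\subsection{On Bergman metrics}
Fix $m$ such that $L_1^m$ is globally generated, and a basis $(s_i)_{1\leq i\leq M}$ of its
sections. Let $S$ be the projective space of $M\times M$ matrices and $U=PGL_M$. For $g\in U$ put
$$u_g=\frac1m\log\Big(\|g\|^{-2}\sum_i\Big|\sum_jg_{ij}s_j\Big|^2\Big),$$
where the Hermitian norm $\|g\|$ is scaled so that $u_g\leq0$. Then $\theta+dd^cu_g\geq0$, and
$\sup u_g$ is bounded.

\begin{lemma}\label{lem:berg}
There is $C_m$ such that $\log I(u_g)\leq(1-\frac{\eps_0}{2})|\ec(u_g)|+C_m$ for all $g\in U$.
\end{lemma}
\begin{proof}
Let $P=Y\times\pb^{M-1}$, and let $W_g$ be the graph of the map given by the sections
$\sum_jg_{ij}s_j$. These sections define a section $\xi$ of $L_1^m\ot\oc_{\pb^{M-1}}(-1)\ot\oc_S(1)$
over the closure $W$ of the family of graphs, and $|\xi|^2=e^{mu_g}$. If $\beta$ is the Chern form of
this bundle, then
$$\ec(u_g)=\int_{W_g}\log|\xi|^2\,\Phi,\qquad
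\Phi=\int_0^{1/m}\big[\Td(Y,\om)\exp(c_1(L,h_0)-x\beta)\big]_d\,dx.$$
By Lemma~\ref{lem:fiber}, $\exp\big((1-\frac{\eps_0}{2})\ec(u_g)\big)$ is comparable to a bounded
semi-algebraic function $\rho$. We apply Lemma~\ref{lem:arcs} to $\rho$, to $I(u_g)$, and to
$\delta=\min(\frac12,\exp\inf u_g)$. The last two are of the required kind once the fixed metrics are
replaced by semi-algebraic ones, which changes them by bounded factors.

An arc is represented by a matrix $g(t)$ with $g(0)\neq0$. It defines an ideal $\af$ as above, and
$W_\gamma$ is the blow-up of $\af$. So $\ec(u_{g(t)})=e\log|t|^2+O(1)$. If $\delta\to0$, then $E\neq0$.
On $E$ we have
$$c_1(L,h_0)-x\beta=a\,\om_H+(1-mx)\theta+x\,\om_{\pb^{M-1}},$$
which is K\"ahler on $P$ for $0<x\leq1/m$. Thus $e>0$, by \eqref{toddpos}.

By \eqref{logest}, applied on the log resolution, a section of $\jc\ot L$ has squared $L^2$ norm
$O(|t|^{-3})$ on the fiber over $t$, for the weight $u_{g(t)}$. Hadamard's inequality and
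Proposition~\ref{prop:A} give
$$I(u_{g(t)})=O\big(|t|^{-2\ell-3k_0}\big)=O\big(|t|^{-2(1-\eps_0)e-2C_0-3k_0}\big).$$
We apply this after a base change of large degree $q$, which multiplies $e$ by $q$. In the original
parameter, the term $2C_0+3k_0$ gets divided by $q$. Hence $\rho I=O(|t|^{\eps_0e/2})$ along the arc.
\end{proof}

\subsection{Conclusion}\label{conclA}
We now prove part (A), in the following form.

\begin{theo}
There are $C,\eps>0$ such that, if $\sup\phi=0$ and $c_1(L,h_0e^{-\phi})\geq c\,\om$, then
$$\tau(Y,\om,L,h_0e^{-\phi})\leq C-\eps\,|\ec(\phi)|.$$
\end{theo}
\begin{proof}
We use Demailly's approximation~\cite{De}. Fix a large integer $m$. The metric of $L_1^m$ with weight
$e^{-(m+1)\phi}$ has curvature at least $(m+1)\om_H-\theta$. Let $(s_i')$ be an orthonormal basis of
$H^0(Y,L_1^m)$ for this metric, and $u=\frac1m\log\sum|s_i'|^2$. In what follows, constants may depend
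on $m$ but not on $\phi$. The Ohsawa-Takegoshi theorem and the definition of $u$ give
$$mu\geq(m+1)\phi-C,\qquad\int_Ye^{mu-(m+1)\phi}\om^d\leq C.$$
The first inequality bounds $\sup u$ from below. Since $\phi\leq0$, the second one bounds it from above.
After adding a bounded constant, we may thus assume $u=u_g$.

Let $\kappa=m/(m+1)$. We have $e^{-\phi}=(e^{-u})^\kappa\,(e^{mu-(m+1)\phi})^{1-\kappa}$. H\"older's
inequality on $Y^{k_0}$ and Lemma~\ref{lem:berg} give
$$\log I(\phi)\leq\kappa\log I(u)+C\leq\Big(1-\frac{\eps_0}{2}\Big)|\ec(u)|+C.$$
On the other hand $\phi\leq\kappa u+C$. By monotonicity and \eqref{compare},
$$|\ec(\phi)|+C\geq|\ec(\kappa u)|\geq\Big(1-\frac{2\cdot4^{d+1}}{m+1}\Big)|\ec(u)|.$$
As $\eps_0$ does not depend on $m$, we can choose $m$ so that
$\log I(\phi)\leq(1-\frac{\eps_0}{4})|\ec(\phi)|+C$. We conclude with \eqref{tauA}.
\end{proof}

The torsion does not change when a constant is added to $\phi$. So part (A) follows from
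\eqref{toddpos} and from \eqref{compare} with $s=1$.

Suppose that $(Y,L)$ comes from a line bundle $\mathcal{L}$ on a regular projective arithmetic variety
$\pi:\mathcal{Y}\to\operatorname{Spec}\zbb$, and that the metrics are invariant under conjugation. The
arithmetic Riemann-Roch theorem~\cite{GS1} now gives
$$-\log\operatorname{Vol}_{L^2}\frac{H^0(\mathcal{Y},\mathcal{L})_\rb}{H^0(\mathcal{Y},\mathcal{L})}
\ \geq\ \widehat{\deg}\,\pi_*\Big(\widehat{\Td}{}^R(\overline{T\mathcal{Y}})\,
\widehat{\ch}(\mathcal{L},h)\Big)-C,$$
with one constant $C$ for all metrics $h$ of curvature at least $c\,\om$.

\subsection{Remark on Hirzebruch surfaces}
Let $S_k=\pb(\oc(1)\oplus\oc(k+1))$, and let $(L,h_0)$ be its tautological bundle with the positive metric
of~\cite{Mou}. The negative section $\Gamma$ has $L\cdot\Gamma=1$, $\Gamma^2=-k$ and $K\cdot\Gamma=k-2$. For
small rational $\eta>0$, the weights $\phi_t=\eta\log(|s_\Gamma|^2+|t|^2)$ define positively curved metrics,
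and $\log I(\phi_t)$ stays bounded as $t\to0$. Lemma~\ref{lem:fiber}, applied to the blow-up of
$\Gamma\times0$, gives $\tau=e\log|t|^2+O(1)$ with
$$e=\int_0^\eta\Big(x\,\Gamma\cdot\big(L-\tfrac12K\big)-\frac{x^2}{2}\Gamma^2\Big)dx
=\frac{(4-k)\eta^2}{4}+\frac{k\eta^3}{6}.$$
For $k\geq5$ and small $\eta$ this is negative, so $\tau\to+\infty$. Mere positivity of the curvature is
therefore not enough in part (A).

\section{Using adjoint ideals}
In this section we prove part (B). We set $n=d-1\geq1$, $S=|D|$ and $U=S\setminus\Sigma$, and we assume that
$U$ and $\Sigma$ are not empty. We now write
$$L'=K_Y\ot L=L_1\ot H^a.$$
The bundle $L_1$ is ample, by the choice of $c$.

\subsection{On Quillen metrics}
Let $P$ be the bundle of rank one quotients of $TY$, and $N$ the universal quotient with its quotient metric.
A smooth divisor $X=\{f=0\}$ lifts to a submanifold $W_X\subset P$, on which $N$ is the normal bundle of $X$.
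Let $W\subset P\times S$ be the closure of this family. The differential $df$ is a section of
$N^{-1}\ot D\ot\oc_S(1)$ over $W$. We fix a metric on $D$ and a Hermitian norm on $H^0(Y,D)$, and we call
$\beta$ the Chern form of $N^{-1}\ot D\ot\oc_S(1)$.

The residue sequence
$$0\to L'\stackrel{f}{\to}L'\ot D\to K_X\ot L\to0$$
identifies $\lambda(K_X\ot L)$ with the fixed line $\lambda(L'\ot D)\ot\lambda(L')^{-1}$. Let $\sigma$ be a
generator of this line, and normalize $\|f\|=1$. The next formula is a version with parameters of those of
Yoshikawa~\cite{Yo}. It holds for every $L$.

\begin{lemma}\label{lem:quillen}
Let $\Theta=\Td(Y,\om)\ch(L')$. Uniformly for $X\in U$,
$$\log\|\sigma\|^2_{Q,X}=-\int_{W_X}\log|df|^2\,\Phi+O(1),\qquad
\Phi=\int_0^1\!\!\int_0^x\big[\Theta\,e^{x\,c_1(D)-y\beta}\big]_n\,dy\,dx.$$
\end{lemma}
\begin{proof}
Let $g(z)=(e^z-1)/z$. For a metric $h$ on $D$, put
$$\Xi(h)=\log\|\sigma\|^2_{Q,Y,h}-\int_Y\log|f|^2_h\,\Theta\,g(c_1(D,h)).$$
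For the fixed metric $h_D$, this is bounded in $f$.

Let $\psi$ be a smooth extension to $Y$ of the function $\log|df|^2$ on $X$, and $h_s=h_De^{-s\psi}$. Then
$df:N\to(D,h_1)$ is an isometry along $X$. In this situation the immersion formula of Bismut and Lebeau
\cite[Theorem 0.1]{BL}, with the Bott-Chern current of a Koszul complex computed in~\cite{BGS2}, states that
$$\log\|\sigma\|^2_{Q,X}=\Xi(h_1)+\int_X\Td^{-1}(N)\,\widetilde{\Td}\,\ch(L'\ot N)+\text{constant}.$$
Here $\widetilde{\Td}$ is, up to sign, the Bott-Chern class of $0\to TX\to TY\to N\to0$, and the constant is a
characteristic number. The integrand comes from a fixed smooth form on $P$, and the volume of $W_X$ is constant.
So the integral is bounded.

Since $g+zg'=e^z$, formula \eqref{anomaly} and the Poincar\'e-Lelong formula give
$$\frac{d}{ds}\Xi(h_s)=-\int_X\psi\,\Theta\,g'(c_1(D,h_s)).$$
On $X$ we have $c_1(D,h_s)=c_1(D)-s\beta$. We integrate in $s$, using $g'(z)=\int_0^1xe^{xz}dx$.
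\end{proof}

\subsection{On $L^2$ metrics}\label{setB}
Consider an arc with $\gamma(0)\in\Sigma$. It defines an irreducible divisor $\xc=\{f=0\}$ in $Y\times T$, whose
only singular fiber is $X_0$. After a base change, we may assume that $\xc$ has a resolution $\varpi:\xc'\to\xc$
whose special fiber is reduced with normal crossings~\cite{KKMS}.

Let $J\subset\oc_\xc$ be the ideal generated by the derivatives of $f$ along $Y$. Then $W_\gamma$ is the blow-up
of $J$, and $E$ is its exceptional divisor. Put
$$e=\int_E\Phi=\int_0^1\!\!\int_0^x\!\!\int_E\Td(Y)\exp(L'+xD-yE)\,dy\,dx.$$

Let $\ac\subset\oc(\xc)$ be the sheaf of those $g$ for which $v(g)+A(v)>0$ for every exceptional divisor $v$ of
an embedded resolution of $\xc$, chosen to be an isomorphism outside $t=0$. It is the adjoint ideal of $\xc$
twisted by $\oc(\xc)$. The residue gives an exact sequence \cite[9.3.48]{La}
$$0\to K_{Y\times T}\to K_{Y\times T}\ot\ac\to\varpi_*K_{\xc'}\to0.$$
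By the Kawamata-Viehweg theorem, $\ac$ satisfies Kodaira vanishing. Put
$$\ell=\lgth\frac{H^0(\oc(\xc)\ot L')}{H^0(\ac\ot L')}.$$
Up to a unit, $t^\ell\sigma$ is an exterior product of sections $\Omega/dt$, where $\Omega$ is a holomorphic
$L$-valued $(n+1)$-form on $\xc'$. We apply \eqref{logest} to $\Omega/t$, which is allowed because the special
fiber is reduced. With Lemmas~\ref{lem:fiber} and~\ref{lem:quillen}, we get
\begin{equation}\label{slopeB}
\tau(X_t,K_{X_t}\ot L)\leq(e-\ell)\log|t|^2+O(\log|\log|t||).
\end{equation}
We have to show that $\ell<e$.

\subsection{On the Jacobian ideal}
The following lemma will make the inequality strict.

\begin{lemma}\label{lem:strict}
There are a component $v$ of the special fiber of a resolution of $\xc$, and a section
$g\in H^0(\ac\ot H^{a_0})$, such that $v(fg)<v(J)$.
\end{lemma}
\begin{proof}
Let $\xc^\nu$ be the normalization of $\xc$. Its special fiber $Z$ is reduced, since that of $\xc'$ is. Let
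$\Omega_0$ be a local generator of the dualizing sheaf of $\xc$, and $\cf$ the conductor. Then $\cf\,\Omega_0$ is
the dualizing sheaf of $\xc^\nu$. The sheaf $J\Omega_0$ is generated by the forms $dt\wedge\alpha$, where $\alpha$
is a holomorphic $n$-form on $Y$. In particular $J\subset\cf$.

\smallskip
\emph{First step: some local section $w$ of $\cf$ is not integral over $J$.}
If $X_0$ is reduced, then $\xc$ is normal and we take $w=1$. Suppose that $X_0=\sum m_i\Gamma_i$ is not reduced,
and that $\cf$ is integral over $J$.

Let $z$ be a point of codimension one of $Z$. The scheme $\xc^\nu$ is Cohen-Macaulay at $z$. So the dualizing
module of $Z$ at $z$ consists of the restrictions of the forms $w\,\Omega_0/dt$, $w\in\cf$. These forms are
integral over the holomorphic $n$-forms of $Y$. They are thus regular on the normalization of $Z$ above $z$. So $Z$
and its normalization have the same dualizing module at $z$. Taking endomorphism rings, we see that $Z$ is normal
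at $z$. Then $\xc^\nu$ is smooth at $z$, and $\cf$ is invertible there. So is $J\oc_{\xc^\nu}$, since $\cf$ contains
it and is integral over it.

It follows that no component of the special fiber of $W_\gamma$ has an image of dimension $n-1$ in $Y$. At a general
point of $Z$, the map $\xc^\nu\to T$ is smooth and its fibers are immersed in $Y$. So the only component above
$\Gamma_i$ is the closure $W_i$ of the lift to $P$ of the smooth part of $\Gamma_i$, and it has multiplicity $m_i$.
The bundle $N^{-1}\ot\oc(\Gamma_i)$ has a non-zero section on $W_i$. We compute the degree of $N\cdot H^{n-1}$ on the
general fiber and on the special fiber:
$$D^2H^{n-1}=\sum m_i\,N\cdot H^{n-1}\cdot W_i\leq\sum m_i\,\Gamma_i^2H^{n-1}.$$
But $D$ is ample, and $D-\Gamma_i$ is effective and non-zero. The Hodge index theorem gives
$$\Gamma_i^2H^{n-1}\leq\frac{(\Gamma_iDH^{n-1})^2}{D^2H^{n-1}}<\Gamma_iDH^{n-1}.$$
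Summing with the weights $m_i$, we reach a contradiction.

\smallskip
\emph{Second step.} Take a resolution of $\xc$ which dominates $W_\gamma$ and is an isomorphism outside $t=0$. Let
$v$ run over the components of its special fiber above the domain of $w$. The number
$$\vartheta=\max_v\frac{v(J)-v(w)}{v(t)}$$
is positive, by the first step. Let $k=\lceil\vartheta\rceil-1\geq0$. We claim that $t^kw\,\Omega_0$ is holomorphic on
the resolution.

Along the components of $Z$ this holds because $w\in\cf$. Any other component $v$ has an image of dimension less than
$n$ in $Y$. Every $n$-form $\alpha$ on $Y$ restricts to zero on it, so $dt\wedge\alpha$ has order at least $v(t)$. Hence
$v(J)+v(\Omega_0)\geq v(t)$, and
$$v(t^kw\,\Omega_0)\geq(k+1)v(t)+v(w)-v(J)\geq0.$$
So $t^kw/f$ comes from a local section of $\ac$. As $k<\vartheta$, we have $v(t^kw)<v(J)$ for some $v$. Finally,
$\ac\ot H^{a_0}$ is globally generated.
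\end{proof}

\subsection{On the colength of adjoint ideals}
\begin{prop}\label{prop:B}
In the situation of \ref{setB}, we have $\ell<e$.
\end{prop}
\begin{proof}
We reduce modulo a large prime $p$, and set $\gc=F^*(G\ot L')$. By Lemma~\ref{lem:frob}, the submodule
$$V=H^0(F^*\ac\ot\gc)\subset H^0(\oc(p\xc)\ot\gc)$$
has colength $r\ell p^{d+1}+O(p^d)$. Let $V_j\subset V$ consist of the sections with a pole of order at most $j$ along
$\xc$. Their leading terms form a submodule
$$B_j=V_j/V_{j-1}\subset H^0(\xc,D^j\ot\gc).$$

\emph{Low order poles.} Choose $k$ with $t^k\oc(\xc)\subset\ac$ and $t^k\in J$. By \eqref{cartier}, the components of a
section of $\ac$ lie in $\ac$. Hence $\ac\subset F^*\ac$. The sheaf $F^*\ac$ is generated by $p$-th powers, so it is
stable under vector fields. If we apply $j-1$ local vector fields $\partial_1,\dots,\partial_{j-1}$ of $Y$ to $t^ks/f$,
we get a section of $F^*\ac$ with leading term
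\begin{equation}\label{leading}
\pm(j-1)!\ t^k\,s\,\partial_1f\cdots\partial_{j-1}f\,/f^j.
\end{equation}
The factorial is invertible for $j\leq p$. By induction, for any fixed $j_0$, the sheaf $F^*\ac$ contains
$t^{k'}\oc(j_0\xc)$ for some $k'$ independent of $p$. So $V_{j_0}$ has colength $O(p^d)$ in $H^0(\oc(j_0\xc)\ot\gc)$, and
\begin{equation}\label{sumB}
r\ell p^{d+1}\leq\sum_{j_0<j\leq p}\lgth\frac{H^0(\xc,D^j\ot\gc)}{B_j}+O(p^d).
\end{equation}
We choose $j_0$ large enough for the applications of (F1) below.

\smallskip
\emph{High order poles.} Let $B'_j=H^0(\xc,J^{j-1}\ot D^j\ot\gc)$. We show that $t^kB_j'\subset B_j$ for $j_0<j\leq p$.

Write $\gc=\gc'\ot H^p$, with $\gc'=F^*(G\ot L_1\ot H^{a-1})$. The sheaf $F^*\ac\ot\gc'$ is a Frobenius pull-back, and so
has a canonical connection $\nabla$. Let $R=H^0(Y,At(H)\ot H)$. In a local frame of $H$, an element of $R$ is the sum
$\partial+q$ of a vector field and a function. The formula $s\mapsto\nabla_\partial s+l\,q\,s$ defines a global operator
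$$F^*\ac\ot\gc'\ot H^l\longrightarrow F^*\ac\ot\gc'\ot H^{l+1}.$$
We apply $j-1$ such operators to the sections of $t^k\oc(\xc)\ot\gc'\ot H^{p-j+1}$. By \eqref{leading}, $B_j$ contains $t^k$
times the image of
$$\operatorname{Sym}^{j-1}R\ot H^0\big(Y\times T,D\ot\gc'\ot H^{p-j+1}\big)\longrightarrow B'_j.$$
Since $R$ generates $TY\ot H$, the scheme $W_\gamma$ embeds in $Y\times T\times\pb(R)$, and $\oc(1)$ restricts to
$D\ot H(-E)$. The map above is the restriction of sections from this product to $W_\gamma$. It is onto, by (F1) applied to
the ideal of $W_\gamma$.

By (F1) again, the colength of $B'_j$ is $\chi\big((\oc_\xc/J^{j-1})\ot D^j\ot\gc\big)$. The map from $\oc_\xc$ to the derived
direct image of $\oc_{W_\gamma}$ has a cone which is supported on $X_0$ and does not depend on $j$. So this colength is
$$\sum_{0\leq i<j-1}\chi\big(E,D^j\ot\gc(-iE)\big)+O(p^n).$$
Replacing $B'_j$ by $t^kB'_j$ adds $O(p^n)$. We sum over $j$ and use (F2). We obtain a Riemann sum for $e$:
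$$\sum_{j_0<j\leq p}\lgth\frac{H^0(\xc,D^j\ot\gc)}{t^kB'_j}=r\,e\,p^{d+1}+O(p^d).$$
With \eqref{sumB}, this gives
\begin{equation}\label{gainB}
r(e-\ell)p^{d+1}\geq\sum_{j_0<j\leq p}\lgth\frac{B_j}{t^kB'_j}-O(p^d).
\end{equation}

\emph{Strictness.} Let $v$ and $g$ be as in Lemma~\ref{lem:strict}. The residue field of $v$ has transcendence degree $n$. So
there are sections $w_0,\dots,w_n$ of some power $H^q$ over $Y\times T$, all of the same order along $v$, such that the
residues of the $w_i/w_0$ are algebraically independent. Let $w$ be a section of $H$ with $v(w)=0$. These properties persist
modulo $p$.

Fix a small $\eta>0$, and let $0\leq i\leq\eta p$. The bundle
$$F^*(G\ot H^{a-a_0-1})\ot L_1^p\ot D^{-i}$$
is globally generated, because $L_1$ is ample. Let $s_i$ be a section with $v(s_i)=0$. Consider the sections
$$g^pf^i\,s_i\;t^l\,w_0^{l_0}\cdots w_n^{l_n}\,w^{p-q\lfloor\eta p\rfloor},\qquad
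0\leq l\leq\eta p,\quad l_0+\dots+l_n=\lfloor\eta p\rfloor.$$
They belong to $V_{p-i}$. Along $v$, the initial forms of their leading terms are linearly independent over the ground field.
Their orders are at most $p\,(v(J)-1)+C\eta p$, with $C$ independent of $\eta$ and $p$. The elements of $B'_{p-i}$ have order at
least $(p-i-1)v(J)$, which is larger if $\eta$ is small. So these sections are linearly independent in $B_{p-i}/t^kB'_{p-i}$.

There are at least $c'p^{n+1}$ of them for each $i$, with $c'>0$. The sum in \eqref{gainB} is thus at least
$c'\eta\,p^{d+1}$, and $e>\ell$.
\end{proof}

\subsection{Conclusion}
We can now prove part (B).

\begin{theo}
There are $C,\eps>0$ such that $\exp\tau(X,K_X\ot L)\leq C\dist(X,\Sigma)^\eps$ for all $X\in U$. In particular,
$\exp\tau(X,K_X\ot L)$ extends to a continuous function on $|D|$ whose zero set is $\Sigma$.
\end{theo}
\begin{proof}
By Lemmas~\ref{lem:quillen} and~\ref{lem:fiber}, $\|\sigma\|_Q^{-2}$ is comparable to a semi-algebraic function $\rho$. Let
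$k=\dim H^0(X,K_X\ot L)$, and fix a basis $(\sigma_i)$ of $H^0(Y,L'\ot D)$. The sphere $\|f\|=1$ is compact. So
$\|\sigma\|^2_{L^2}$ is comparable to the sum of the Gram determinants of all $k$-tuples of residues of the $\sigma_i/f$, that
is, to
$$I(X)=\int_{X^k}\ \sum_{i_1<\dots<i_k}|\det\sigma_{i_l}(x_j)|^2\prod_j|df(x_j)|^{-2}\om^n(x_j).$$
Up to a bounded factor, the integrand is semi-algebraic. Let $\delta=\min(\frac12,\dist(\cdot,\Sigma))$, for the chordal distance.
By \eqref{slopeB} and Proposition~\ref{prop:B}, the hypothesis of Lemma~\ref{lem:arcs} holds. This gives the inequality. The
torsion is continuous on $U$, because the dimensions of the cohomology groups are constant.
\end{proof}

\subsection{Remark on isolated singularities}
Every germ $f_0:(\cb^{n+1},0)\to(\cb,0)$ with an isolated critical point is the only singularity of some family of projective
hypersurfaces with smooth total space (see~\cite{EF}). Let $\mu$ be its Milnor number and $\alpha_i\in(0,n+1)$ its spectral
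numbers. The spectral genus of~\cite{EF} is $\widetilde p_g=\sum_{\alpha_i<1}(1-\alpha_i)$.

Make a base change of sufficiently divisible degree $q$. The divisor $E$ lies over a point, and $e=q\mu/(n+2)!$. The length $\ell$
is the geometric genus of $f_0-t^q$, which is the number of its spectral numbers $\alpha_i+j/q$ ($0<j<q$) not exceeding
$1$~\cite{Sa}. So $\ell=q\,\widetilde p_g$. Proposition~\ref{prop:B} then reads $\widetilde p_g<\mu/(n+2)!$, which is the weak form
of the conjecture of~\cite{EF}.

\subsection{Remark on quadrics}
Take $Y=\pb^3$, $D=\oc(2)$ and $L$ trivial, and let now $H$ be the hyperplane class. Then $X$ is the Hirzebruch surface $S_0$. The
only cohomology of $K_X$ is $H^2=\cb$, and $\|\sigma\|_{L^2}$ is constant. By Lemmas~\ref{lem:fiber} and~\ref{lem:quillen},
$\tau(X_t,K_{X_t})=e\log|t|^2+O(1)$ along an arc. When $X_0$ is reduced,
$$e=\frac{E^3}{24}+\frac{H\cdot E^2}{12}.$$
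For $x_0x_1+x_2^2+tx_3^2$, we find $e=\frac1{24}$.

For $x_0x_1+t(x_2^2+x_3^2)$, the ideal $J$ is that of the line $x_0=x_1=t=0$. The exceptional divisor $\mathbf{E}$ of the blow-up of
this line in $\pb^3\times T$ has $H\mathbf{E}^3=1$ and $\mathbf{E}^4=2$, and $W_\gamma$ has class $2H-\mathbf{E}$. So $E^3=0$,
$H\cdot E^2=-1$ and $e=-\frac1{12}$.

Thus $\exp\tau(X,K_X)$ tends to $0$ along the first family and to $+\infty$ along the second. By Serre duality, this is the function
whose continuous extension is asked for in~\cite{EF}. The twist by $L$ cannot be omitted in part (B).

\section{Appendix}
We prove Lemma~\ref{lem:arcs}. We use only the elementary theory of semi-algebraic sets~\cite{BCR}. Much finer results on such
integrals are in~\cite{CLR}.

Embed the projective space in a cube of some $\rb^M$ by a real algebraic map, and let $k=\dim_\rb Z_s$. The volume of $Z_s$ is
comparable to the sum of the pull-backs of the Lebesgue measure by the coordinate projections to $\rb^k$. In a fiber of such a
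projection, the number of points where it is a local diffeomorphism is uniformly bounded. Summing $F$ over these points, we may assume
that $Z_s=[0,1]^k$.

The suprema of $\rho$ and $F$ over $\{\delta\geq y\}$ are finite semi-algebraic functions of $y$. So $\rho,F\leq\delta^{-q}$ for some
integer $q$. Adding $\delta^{q+1}$ to $F$ does not affect the hypothesis. After increasing $q$, we have $\delta^q\leq F\leq\delta^{-q}$.
Put
$$F^\sharp(s,x_1,\dots,x_{k-1})=\sup_{y>0}\ y\cdot\operatorname{meas}\{x_k:\ F(s,x)\geq y\}.$$
The set in braces is a union of a bounded number of intervals with semi-algebraic endpoints. So $F^\sharp$ is semi-algebraic. It
satisfies the same bounds as $F$. Integrating the distribution function of $F$, we get
$$F^\sharp\leq\int_0^1F\,dx_k\leq\big(1+2q\,|\log\delta|\big)F^\sharp.$$
After $k$ steps we obtain a semi-algebraic function $I^\sharp$ on $U$ with
$$I^\sharp\leq I\leq(1+2q|\log\delta|)^kI^\sharp.$$

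There is nothing to prove if $\inf\delta>0$. Otherwise $\delta$ takes all small values. Let $m(y)$ be the supremum of $\rho I^\sharp$ on
$\{\delta=y\}$. Choose a semi-algebraic curve $s(y)$ with $\delta(s(y))=y$ and $\rho I^\sharp(s(y))\geq m(y)/2$. By Puiseux's theorem,
for some integer $l$ the coordinates of $s(t^l)$ are convergent power series, algebraic over $\cb(t)$. They define an arc. By hypothesis
$m(y)=O(y^\eta)$ for some $\eta>0$. Hence $\rho I\leq C\delta^{\eta/2}$ on $U$. \qed

\begin{thebibliography}{KKMS}
\bibitem[Ar]{Ar} D. Arapura, \emph{Frobenius amplitude and strong vanishing theorems for vector bundles}, Duke Math. J. 121 (2004).
\bibitem[Be]{Be} R. Berman, \emph{Analytic torsion, vortices and positive Ricci curvature}, arXiv:1006.2988.
\bibitem[BGS1]{BGS} J.-M. Bismut, H. Gillet, C. Soul\'e, \emph{Analytic torsion and holomorphic determinant bundles I--III}, Comm. Math. Phys. 115 (1988).
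\bibitem[BGS2]{BGS2} J.-M. Bismut, H. Gillet, C. Soul\'e, \emph{Complex immersions and Arakelov geometry}, The Grothendieck Festschrift I, Birkh\"auser, 1990.
\bibitem[BL]{BL} J.-M. Bismut, G. Lebeau, \emph{Complex immersions and Quillen metrics}, Publ. Math. IH\'ES 74 (1991).
\bibitem[BV]{BV} J.-M. Bismut, E. Vasserot, \emph{The asymptotics of the Ray-Singer analytic torsion associated with high powers of a positive line bundle}, Comm. Math. Phys. 125 (1989).
\bibitem[BCR]{BCR} J. Bochnak, M. Coste, M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.
\bibitem[BHJ]{BHJ} S. Boucksom, T. Hisamoto, M. Jonsson, \emph{Uniform K-stability and asymptotics of energy functionals in K\"ahler geometry}, J. Eur. Math. Soc. 21 (2019).
\bibitem[CLR]{CLR} G. Comte, J.-M. Lion, J.-P. Rolin, \emph{Nature log-analytique du volume des sous-analytiques}, Illinois J. Math. 44 (2000).
\bibitem[De]{De} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).
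\bibitem[EF]{EF} D. Eriksson, G. Freixas i Montplet, \emph{The spectral genus of an isolated hypersurface singularity and a conjecture relating to the Milnor number}, arXiv:2405.03450.
\bibitem[Fa]{Fa} H. Fang, \emph{On a multi-particle Moser-Trudinger inequality}, arXiv:math/0401210.
\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem[GS1]{GS1} H. Gillet, C. Soul\'e, \emph{An arithmetic Riemann-Roch theorem}, Invent. Math. 110 (1992).
\bibitem[GS2]{GS2} H. Gillet, C. Soul\'e, \emph{Upper bounds for regularized determinants}, Comm. Math. Phys. 199 (1998).
\bibitem[Ha]{Ha} M. Hajli, \emph{Sur une in\'egalit\'e fonctionnelle sur les vari\'et\'es toriques avec application \`a la torsion analytique holomorphe}, arXiv:1301.1798.
\bibitem[HY]{HY} N. Hara, K. Yoshida, \emph{A generalization of tight closure and multiplier ideals}, Trans. Amer. Math. Soc. 355 (2003).
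\bibitem[KKMS]{KKMS} G. Kempf, F. Knudsen, D. Mumford, B. Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.
\bibitem[Ko]{Ko} K. K\"ohler, \emph{Holomorphic torsion on Hermitian symmetric spaces}, J. Reine Angew. Math. 460 (1995).
\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.
\bibitem[Mor]{Mor} A. Moriwaki, \emph{The continuity of Deligne's pairing}, Internat. Math. Res. Notices (1999).
\bibitem[Mou]{Mou} C. Mourougane, \emph{Analytic torsion of Hirzebruch surfaces}, arXiv:math/0401029.
\bibitem[OPS]{OPS} B. Osgood, R. Phillips, P. Sarnak, \emph{Compact isospectral sets of surfaces}, J. Funct. Anal. 80 (1988).
\bibitem[Pa]{Pa} S. T. Paul, \emph{Hyperdiscriminant polytopes, Chow polytopes, and Mabuchi energy asymptotics}, Ann. of Math. 175 (2012).
\bibitem[RS]{RS} D. B. Ray, I. M. Singer, \emph{Analytic torsion for complex manifolds}, Ann. of Math. 98 (1973).
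\bibitem[Sa]{Sa} M. Saito, \emph{On the exponents and the geometric genus of an isolated hypersurface singularity}, Proc. Sympos. Pure Math. 40, Part 2 (1983).
\bibitem[Ta]{Ta} S. Takagi, \emph{A characteristic $p$ analogue of plt singularities and adjoint ideals}, Math. Z. 259 (2008).
\bibitem[Wo]{Wo} S. Wolpert, \emph{Asymptotics of the spectrum and the Selberg zeta function on the space of Riemann surfaces}, Comm. Math. Phys. 112 (1987).
\bibitem[Yo]{Yo} K.-I. Yoshikawa, \emph{On the singularity of Quillen metrics}, Math. Ann. 337 (2007).
\end{thebibliography}

\end{document}
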